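\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,esint,hyperref}
\setlist[enumerate,1]{label=(\roman*)}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand\R{\mathbb R}
\newcommand\M{\mathrm M}
\newcommand\A{\mathcal A}
\newcommand\Q{\mathcal Q}
\newcommand\W{\mathcal W}
\renewcommand\P{\mathcal P}
\renewcommand\S{\mathcal S}
\renewcommand\H{\mathcal H^{d-1}}
\newcommand\loc{\mathrm{loc}}
\newcommand\dd{\,\mathrm d}
\DeclareMathOperator\var{var}
\DeclareMathOperator\diam{diam}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\Err{Err}

\begin{document}

\title{The Variation of Uncentered Maximal Operators\\ without a Tiling Condition}
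\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the uncentered maximal operator with respect to a collection of sets in $\R^d$, $d\ge2$, that satisfy an inner cone condition. Weigt proved a variation bound for collections with a tiling property and asked whether this property is needed. We prove the bound under a weaker hypothesis that involves neither tilings nor invariance. We then characterize the collections all of whose enlargements satisfy the bound: they are those that cross every hyperplane at every location and scale.

Without any hypothesis on the collection the bound is false, even for dyadic cubes. For arbitrary collections with $N$ scales we show that the best constant has order $N^{(d-1)/(2d-1)}$.
\end{abstract}

\section{Introduction}

Let $d\ge2$. Given a collection $\Q$ of bounded open subsets of $\R^d$ and a real-valued function $f\in L^1_\loc(\R^d)$, define
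\[
\M_\Q f(x)=\max\Bigl\{f(x),\sup_{Q\in\Q,\ x\in Q}f_Q\Bigr\},
\qquad
f_Q=\frac1{|Q|}\int_Qf .
\]
Kinnunen \cite{Ki} showed that the Hardy--Littlewood maximal operator is bounded on $W^{1,p}(\R^d)$ for $p>1$, and Haj\l asz and Onninen \cite{HO} asked whether the gradient bound persists at $p=1$. Weigt \cite{W} proved the endpoint inequality
\begin{equation}\label{eq_goal}
\var\M_\Q f\le C\var f
\end{equation}
for the collection of all cubes, and more generally for every $L$-complete collection of $\Lambda$-stars. Completeness asks that the sets can be tiled repeatedly by boundedly many smaller stars, and that $\Q$ contains those tiles which contain a member of $\Q$. Whether this is needed is left open in \cite[Remark~2.7]{W}.

We work with \emph{$\Lambda$-domains}, see Definition~\ref{def_domain}. They include the open $\Lambda$-stars and, for suitable $\Lambda$, the convex sets of bounded eccentricity and the similar copies of any bounded Lipschitz domain. A half-space \emph{bisects} a ball if its boundary contains the center. Our main results are the following two theorems.

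\begin{theo}\label{theo_char}
For a collection $\P$ of $\Lambda$-domains in $\R^d$ the following are equivalent.
\begin{enumerate}
\item There is an $L$ such that for every ball $B$ and every half-space $H$ that bisects $B$, some $P\in\P$ satisfies
\[
P\subset B,\qquad\min\{|P\cap H|,|P\setminus H|\}\ge|B|/L.
\]
\item For every $\Lambda'\ge\Lambda$ there is a $C$ such that \eqref{eq_goal} holds for every collection $\Q\supset\P$ of $\Lambda'$-domains and every $f$ with $\var f<\infty$.
\item There is a $C$ such that \eqref{eq_goal} holds whenever $\Q$ is the union of $\P$ and finitely many cubes, and $\var f<\infty$.
\end{enumerate}
\end{theo}

We say that $Q$ has \emph{scale} $k\in\mathbb Z$ if $2^{k-1}<\diam Q\le2^k$.

\begin{theo}\label{theo_sharp}
Let $\Q$ be any collection of $\Lambda$-domains with at most $N$ different scales. Then for every $f$ with $\var f<\infty$ we have
\[
\var\M_\Q f\le C_{d,\Lambda}N^{\frac{d-1}{2d-1}}\var f.
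\]
For every $N$ this is sharp up to the constant, already for finite collections of dyadic cubes. Moreover, there are a collection $\Q$ of dyadic cubes and a bounded $f\ge0$ with $\var f<\infty$ and $\var\M_\Q f=\infty$.
\end{theo}

The positive part of Theorem~\ref{theo_char} is a case of Theorem~\ref{theo_main}, which holds in every open set and also contains the variation bound of \cite{W} for $d\ge2$. The collection of all balls satisfies (i), so the uncentered Hardy--Littlewood maximal operator, which \cite{W} does not reach, is included. So is every operator that averages over all balls and over an arbitrary further collection of $\Lambda$-domains. The collection of all dyadic cubes satisfies \eqref{eq_goal} but not (i). Hence adding finitely many cubes to it can make the constant arbitrarily large.

In one dimension the endpoint bound is due to Tanaka \cite{Ta} and Aldaz and P\'erez L\'azaro \cite{AP} for the uncentered operator, and to Kurka \cite{Ku} for the centered one. In higher dimensions Luiro \cite{Lu} treated radial functions, and Weigt treated characteristic functions \cite{Wchar} and the dyadic operator \cite{Wdyad}. Recently the centered problem was solved for disks by OpenAI \cite{OA}, and in all dimensions for convex bodies with $C^{1,\theta}$ boundary by Long \cite{Lo}. Those two papers concern operators that commute with translations and dilations, and we do not use their methods.

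We follow \cite{Wchar,Wdyad,W} in starting from the coarea formula and in sorting the sets of $\Q$ by the density of the superlevel set of $f$ in them. From \cite{Wdyad,W} we also take the idea of charging a set of low density to higher levels of $f$ on smaller scales, and of summing a geometric series over the scales. The tilings are replaced by a measure of how far $f$ is from being monotone along lines. Its sum over all scales is bounded by $\var f$, and a set for which it is small is close to a half-space. This use of monotonicity goes back to Cheeger and Kleiner \cite{CK} and Cheeger, Kleiner and Naor \cite{CKN}; we prove the Euclidean version that we need. The counterexamples use a function that grows logarithmically towards a hyperplane, together with cubes that reach across the hyperplane with only a corner.

\section{Preliminaries and core results}

Let $\Omega\subset\R^d$ be open. We write $\var_\Omega f$ for the total variation of the distributional gradient of $f\in L^1_\loc(\Omega)$. For a measurable set $E$, let $\overline E^*$ be the set of points at which $E$ does not have density zero, and let $\partial_*E=\overline E^*\cap\overline{E^c}^*$. The coarea formula reads
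\[
\var_\Omega f=\int_\R\H(\partial_*\{f>t\}\cap\Omega)\dd t .
\]
For this, the relative isoperimetric inequality in balls, traces and the lower semicontinuity of the variation we refer to \cite{AFP}. Balls and cubes are open unless stated otherwise, $r(B)$ is the radius of $B$, and $aB$ is its concentric dilate. Implicit constants depend only on $d$, $\Lambda$ and, where it occurs, $L$.

\begin{defi}\label{def_domain}
Let $\Lambda\ge1$. As in \cite{W}, a set $S$ is a \emph{$\Lambda$-star of radius $r$} if there is a ball $B$ of radius $r$ with $B\subset S\subset\Lambda\overline B$ such that $S$ contains the convex hull of $B\cup\{x\}$ for all $x\in S$. A bounded open set $Q$ is a \emph{$\Lambda$-John domain} with center $c_Q$ if every $y\in Q$ is joined to $c_Q$ by a curve $\gamma$ in $Q$ with $\dist(\gamma(t),Q^c)\ge|\gamma(t)-y|/\Lambda$.

A \emph{$\Lambda$-domain} is a $\Lambda$-John domain $Q$ which is a union of $\Lambda$-stars of radius at least $r(Q):=\diam Q/(2\Lambda)$. We put $B(Q)=B(c_Q,r(Q))$, so that $B(Q)\subset Q\subset2\Lambda B(Q)$.
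\end{defi}

Every open $\Lambda$-star is a $\Lambda$-domain. We use the following facts from \cite{W}, whose numbering we take from the arXiv version.

\begin{lem}\label{lem_cited}\
\begin{enumerate}
\item \textup{\cite[Proposition~3.11]{W}} Let $B$ be a ball, $K>0$, and let $\A$ be a collection of $\Lambda$-domains of diameter at least $Kr(B)$. Then $\H(B\cap\partial\bigcup\A)\lesssim_Kr(B)^{d-1}$.
\item \textup{\cite[Remark~3.5, Corollary~4.5]{W}} Let $f\in L^1_\loc(\Omega)$ with $\var_\Omega f<\infty$. Then $f$ is integrable on every $\Lambda$-John domain in $\Omega$, and $\M_\Q f\in L^{d/(d-1)}_\loc(\Omega)$ for every collection $\Q$ of such domains.
\item \textup{\cite[Lemma~3.9]{W}} For measurable sets, $\partial_*(F\cup E)\subset(\partial_*F\setminus\overline E^*)\cup\partial_*E$.
\end{enumerate}
\end{lem}

Part (i) is stated in \cite{W} for stars; we apply it to the stars that make up the domains.

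\begin{defi}\label{def_weak}
Let $\Q$ be a collection of $\Lambda$-domains and $L\ge2$. A $\Lambda$-domain is \emph{available} if it belongs to $\Q$ or contains no member of $\Q$.
\begin{enumerate}
\item $Q\in\Q$ is \emph{$L$-linked} if for almost every $x\in Q$ there are available domains $Q=P_0,P_1,\ldots$, all contained in $Q$, with $\diam P_i\to0$ and
\[
\dist(x,P_i)\le L\diam P_i,\qquad|P_i\cap P_{i+1}|\ge\max\{|P_i|,|P_{i+1}|\}/L.
\]
\item $Q\in\Q$ is \emph{$L$-crossed} if for every ball $B\subset Q$ and every half-space $H$ that bisects $B$ there is an available $P\subset B$ with $\min\{|P\cap H|,|P\setminus H|\}\ge|B|/L$.
\end{enumerate}
We call $\Q$ \emph{weakly $L$-complete} if each of its members is $L$-linked or $L$-crossed.
\end{defi}

Given $f$, we call $Q\in\Q$ \emph{hidden} if there is a $P\in\Q$ with $Q\subset P$, $\diam P\ge2\diam Q$ and $f_P\ge f_Q$. The core of the paper is the following finite statement, proved in Section~\ref{sec_finite}.

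\begin{theo}\label{theo_finite}
Let $f\in L^1_\loc(\Omega)$ with $\var_\Omega f<\infty$, and let $\A$ be a finite collection of $\Lambda$-domains in $\Omega$.
\begin{enumerate}
\item If $\A$ consists of non-hidden members of a weakly $L$-complete collection of $\Lambda$-domains in $\Omega$, then $\var_\Omega\M_\A f\lesssim\var_\Omega f$.
\item If $\A$ has at most $N$ scales, then $\var_\Omega\M_\A f\lesssim N^{\frac{d-1}{2d-1}}\var_\Omega f$.
\end{enumerate}
\end{theo}

In Section~\ref{sec_approx} we deduce the general case.

\begin{theo}\label{theo_main}
Let $f\in L^1_\loc(\Omega)$ with $\var_\Omega f<\infty$, and let $\Q$ be a collection of $\Lambda$-domains in $\Omega$. Then $\M_\Q f\in L^{d/(d-1)}_\loc(\Omega)$, and the following hold.
\begin{enumerate}
\item If $\Q$ is weakly $L$-complete, then $\var_\Omega\M_\Q f\le C_{d,L,\Lambda}\var_\Omega f$.
\item If $\Q$ has at most $N$ scales, then $\var_\Omega\M_\Q f\le C_{d,\Lambda}N^{\frac{d-1}{2d-1}}\var_\Omega f$.
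\end{enumerate}
\end{theo}

\begin{cor}\label{cor_cases}
The bound $\var_\Omega\M_\Q f\lesssim\var_\Omega f$ holds in each of the following cases.
\begin{enumerate}
\item $\Q$ is an $L$-complete collection of $\Lambda$-stars in $\Omega$ in the sense of \cite{W}.
\item $\Q$ is a collection of $\Lambda$-domains in $\Omega$, and for every ball $B\subset\Omega$ there is a $P\in\Q$ with $L^{-1}B\subset P\subset B$.
\end{enumerate}
Case (ii) applies, with suitable $L$, as soon as $\Q$ contains all those translated dilates of one $\Lambda$-domain that lie in $\Omega$.
\end{cor}

\begin{proof}
In case (ii) every member is $2L^d$-crossed. In case (i) we may assume that all stars are open, and then inclusions up to null sets are true inclusions \cite[Proposition~2.9, Lemma~3.3]{W}. By definition, $\Q$ lies in a collection of $\Lambda$-stars in which every $P$ is, up to a null set, a disjoint union of children $P'$ with $|P|/L\le|P'|<|P|$. Furthermore, a child of a member of $\Q$ belongs to $\Q$ if it contains a member of $\Q$. By induction all descendants of $Q\in\Q$ are available. There are at least two children, so $|P'|\le(1-1/L)|P|$. Thus the descendants that contain a given point show that $Q$ is $L$-linked.
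\end{proof}

\begin{rem}
We do not claim that weak completeness is necessary for an individual collection; the necessity in Theorem~\ref{theo_char} concerns bounds that survive enlargement. We also do not address the question in \cite[Remark~2.15]{W} about the collection of all $\Lambda$-John domains.
\end{rem}

\section{The finite case}\label{sec_finite}

Fix $f\in L^1_\loc(\Omega)$ with $\var_\Omega f<\infty$ and write $E_t=\{f>t\}$. Define a measure $\mu$ on $\Omega\times\R$ by
\[
\int g\dd\mu=\int_\R\int_{\partial_*E_t\cap\Omega}g(x,t)\dd\H(x)\dd t .
\]
Its total mass is $\var_\Omega f$.

\subsection{Preparations}

Fix an integer $m$ with $2^m\ge4\Lambda\sqrt d$. For a $\Lambda$-domain $Q$ of scale $k$, let $R(Q)$ be the half-open dyadic cube of side $2^{k-m}$ that contains $c_Q$. Then $R(Q)\subset Q$, and $|R(Q)|\ge4\theta|Q|$ for some $\theta=\theta(d,\Lambda)>0$. If $Q\subset\Omega$ and $m_R$ denotes a fixed median of $f$ on $R=R(Q)$, then
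\begin{equation}\label{eq_median}
|Q\cap E_t|\ge2\theta|Q|\quad\text{for }t<m_R,\qquad|Q\setminus E_t|\ge2\theta|Q|\quad\text{for }t\ge m_R.
\end{equation}
A collection is \emph{separated} if $Q\mapsto R(Q)$ is injective on it. In that case the balls $Q^*:=B(c_Q,2^{k+1})\supset Q$ of any one scale $k$ have bounded overlap.

A ball $B$ is \emph{balanced} for $E$ if $|E\cap B|=|B|/2$. Such a ball satisfies
\begin{equation}\label{eq_iso}
r(B)^{d-1}\lesssim\H(\partial_*E\cap B).
\end{equation}
We use the Vitali lemma in this form: a family of balls of bounded radius has a countable disjoint subfamily such that each $B$ in the family meets a selected ball $W$ with $r(B)\le2r(W)$. Then $5\Lambda B\subset13\Lambda W$.

Part (iii) of the next lemma is a known weighted Poincar\'e inequality, compare \cite{BS,Hu}.

\begin{lem}\label{lem_balanced}
Let $Q$ be a $\Lambda$-domain and let $E$ be measurable. In (i) and (ii) assume that $E$ fills at most half of $\frac12B(Q)$.
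\begin{enumerate}
\item If $E$ has density one at $x\in\overline Q$, then there is a balanced ball $B$ with $2B\subset Q$ and $x\in5\Lambda B$.
\item There are disjoint balanced balls $B_i$ with $2B_i\subset Q$ and $|E\cap Q|\lesssim\sum_i|B_i|$.
\item $\displaystyle\min\{|Q\cap E|,|Q\setminus E|\}\lesssim\int_{\partial_*E\cap Q}\dist(x,Q^c)\dd\H(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a ball $B$ admissible if $2B\subset Q$ and $x\in4\Lambda\overline B$. The ball $\frac12B(Q)$ is admissible. We claim that it can be deformed continuously, through admissible balls, into arbitrarily small ones. This is clear if $x=c_Q$. Otherwise let $0<s<|x-c_Q|$, take $y\in Q$ with $|y-x|<s/2$, and follow its John curve $\gamma$ from $c_Q$ until the distance to $x$ first equals $s$. On this part of the curve $\dist(\gamma(t),Q^c)\ge|\gamma(t)-x|/(2\Lambda)$, so the balls $B(\gamma(t),|\gamma(t)-x|/(4\Lambda))$ are admissible. The first of them is obtained by shrinking $\frac12B(Q)$, and the claim follows.

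The set $E$ fills more than half of every sufficiently small admissible ball, so (i) follows from the intermediate value theorem. The Lebesgue density theorem and the Vitali lemma give (ii). For (iii), apply (ii) to $E$ or to its complement, and use \eqref{eq_iso} together with $\dist(x,Q^c)\ge r(B_i)$ on $B_i$.
\end{proof}

\subsection{Domains with large intersection}

For stars the following bound is \cite[Proposition~3.16]{W} with an extra factor $1-\log v$. For balls that factor was removed in \cite[Proposition~5.3]{Wchar}; see also \cite{Wvit}. We have to remove it in general to obtain the sharp bound in Theorem~\ref{theo_sharp}.

\begin{pro}\label{pro_high}
Let $0<v\le1$, let $E$ be measurable, and let $\A$ be a finite collection of $\Lambda$-domains with $|E\cap Q|\ge v|Q|$ for all $Q\in\A$. Then $U=\bigcup\A$ satisfies
\[
\H(\partial U\setminus\overline E^*)\lesssim v^{-\frac{d-1}d}\H(\partial_*E\cap U).
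\]
\end{pro}

\begin{proof}
Apply the Vitali lemma to all balanced balls $B$ with $2B\subset U$, and call the selected family $\W$. By \eqref{eq_iso},
\begin{equation}\label{eq_W}
\sum_{W\in\W}r(W)^{d-1}\lesssim\H(\partial_*E\cap U).
\end{equation}
Each point of $\partial U$ lies on the boundary of some $Q\in\A$, so we consider only those $Q$ for which $\partial Q$ meets $\partial U$. If such a $Q$ meets $W\in\W$, then $r(W)\le\diam Q$ because $2W\subset U$.

First consider the $Q$ for which $E$ fills at least half of $\frac12B(Q)$. Let $x\in\partial Q\cap\partial U\setminus\overline E^*$. Lemma~\ref{lem_balanced}(i), applied to $E^c$, gives a $W\in\W$ that meets $Q$ and has $x\in13\Lambda W$. Thus
\[
x\in13\Lambda W\cap\partial\bigcup\{Q'\in\A:\diam Q'\ge r(W)\}.
\]
By Lemma~\ref{lem_cited}(i), the set of all these $x$ has measure at most a constant times the left side of \eqref{eq_W}.

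Let $\A_k$ consist of the remaining $Q$ of scale $k$, and put $\sigma=v^{1/d}$. For $Q\in\A_k$, Lemma~\ref{lem_balanced}(i) shows that the balls $13\Lambda W$ with $W\cap Q\ne\emptyset$ cover almost all of $E\cap Q$. Hence $(\sigma2^k)^d\lesssim\sum_{W\cap Q\ne\emptyset}r(W)^d$, which implies
\begin{equation}\label{eq_twosided}
(\sigma2^k)^{d-1}\lesssim\sum_{W\cap Q\ne\emptyset}r(W)^{d-1}\min\Bigl\{\frac{r(W)}{\sigma2^k},\Bigl(\frac{\sigma2^k}{r(W)}\Bigr)^{d-1}\Bigr\}.
\end{equation}
Indeed, if some $r(W)\ge\sigma2^k$, then that term alone equals the left side. Otherwise the minimum is always its first entry.

Let $\A_k'$ be a maximal disjoint subcollection of $\A_k$. Lemma~\ref{lem_cited}(i) gives $\H(\partial\bigcup\A_k)\lesssim2^{k(d-1)}\#\A_k'$, and each $W$ meets boundedly many members of $\A_k'$. Now sum \eqref{eq_twosided} over $Q\in\A_k'$ and $k\in\mathbb Z$. Since $d\ge2$, the minimum has a bounded sum over $k$, and \eqref{eq_W} completes the proof.
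\end{proof}

\subsection{Reducing to separated thin domains}

We call a $\Lambda$-domain $Q\subset\Omega$ of scale $k$ \emph{interior} if $B(c_Q,2^{k+3})\subset\Omega$, and \emph{$v$-thin} if $|Q\cap\{f>f_Q\}|\le v|Q|$. Its \emph{mass} is
\[
A(Q)=\int_Q(f-f_Q)_+=\int_Q(f_Q-f)_+=\int_{f_Q}^\infty|E_t\cap Q|\dd t .
\]

\begin{pro}\label{pro_reduce}
Let $0<v\le\theta$. Every finite collection $\A$ of $\Lambda$-domains in $\Omega$ has a separated subcollection $\S$ of $v$-thin interior domains with
\[
\var_\Omega\M_\A f\lesssim v^{-\frac{d-1}d}\var_\Omega f+\sum_{Q\in\S}\frac{A(Q)}{\diam Q}.
\]
The implicit constant does not depend on $v$.
\end{pro}

\begin{proof}
Split the $Q\in\A$ with $f_Q>t$ into the collection $\A_1^t$ of those with $|Q\cap E_t|>v|Q|$ and the rest $\A_2^t$. We have $\{\M_\A f>t\}=E_t\cup\bigcup\A_1^t\cup\bigcup\A_2^t$. The coarea formula, Lemma~\ref{lem_cited}(iii) and Proposition~\ref{pro_high} therefore give
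\[
\var_\Omega\M_\A f\lesssim v^{-\frac{d-1}d}\var_\Omega f+\int_\R\H\Bigl(\partial\bigcup\A_2^t\Bigr)\dd t.
\]
Every $Q\in\A_2^t$ is $v$-thin, and $m_{R(Q)}\le t<f_Q$ by \eqref{eq_median}. For each cube $R$ that occurs as $R(Q)$ for a $v$-thin $Q\in\A$, let $Q_R$ be such a $Q$ with the largest average. By Lemma~\ref{lem_cited}(i) the last integral is at most a constant times
\[
\sum_R(f_{Q_R}-m_R)_+(\diam Q_R)^{d-1}\lesssim\sum_R\frac{A(Q_R)}{\diam Q_R},
\]
where we used that $f\le m_R$ on half of $R$. Let $\S$ consist of those $Q_R$ that are interior.

If $Q=Q_R$ has scale $k$ and is not interior, then $\dist(x,\Omega^c)\le2^{k+4}$ on $Q$. Since $Q$ is $v$-thin, Lemma~\ref{lem_balanced}(iii) gives $A(Q)\lesssim\int_{Q\times\R}\dist(x,\Omega^c)\dd\mu$. By separation, all these $Q$ together contribute at most a constant times
\[
\int\sum_{k:\,2^{k+4}\ge\dist(x,\Omega^c)}2^{-k}\dist(x,\Omega^c)\dd\mu\lesssim\var_\Omega f.\qedhere
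\]
\end{proof}

\subsection{The monotonicity defect}

For a function $u$ let $Tu(x,h)$ be the distance from $u(x)$ to the interval with endpoints $u(x-h)$ and $u(x+h)$. Then
\begin{gather}
|u(x+h)-u(x)|+|u(x)-u(x-h)|=|u(x+h)-u(x-h)|+2Tu(x,h),\label{eq_triangle}\\
Tu(x,h)=\int_\R T1_{\{u>t\}}(x,h)\dd t.\label{eq_layer}
\end{gather}
Also $T(\varphi\circ u)\le Tu$ if $\varphi$ is monotone and $1$-Lipschitz. For $j\in\mathbb Z$ put
\[
T_ju(x)=\fint_{|h|<2^j}Tu(x,h)\dd h,\qquad D_ju(x)=\fint_{|h|<2^j}|u(x+h)-u(x)|\dd h.
\]
Integrating \eqref{eq_triangle} over $x$ in a set $G$ and averaging over $h$ gives
\begin{equation}\label{eq_doubling}
\int_GD_ju=\int_GT_ju+\frac12\fint_{|h|<2^j}\int_{G-h}|u(y+2h)-u(y)|\dd y\dd h.
\end{equation}
For an interior domain $Q$ of scale $k$ we define
\[
\Err(u,Q)=\sum_{j\le k+1}\int_{Q^*}T_ju.
\]
By \eqref{eq_layer} we have $\Err(f,Q)=\int_\R\Err(1_{E_t},Q)\dd t$.

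\begin{lem}\label{lem_defect}\
\begin{enumerate}
\item Every separated collection $\S$ of interior domains satisfies
\[
\sum_{Q\in\S}\frac{\Err(f,Q)}{\diam Q}\lesssim\var_\Omega f.
\]
\item If $j\le n$ and $u$ is integrable on $B(z,\rho+2^{n+1})$, then
\[
\int_{B(z,\rho)}D_ju\le2^{j-n+1}\int_{B(z,\rho+2^{n+1})}|u|+\sum_{l=j}^{n-1}2^{j-l}\int_{B(z,\rho+2^n)}T_lu.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Omega_j=\{x:\dist(x,\Omega^c)>2^j\}$ and $a_j=2^{-j}\int_{\Omega_j}D_jf$. The usual translation estimate gives $0\le a_j\le\var_\Omega f$. For $|h|<2^j$ we have $\Omega_j-h\supset\Omega_{j+1}$, so \eqref{eq_doubling} yields $2^{-j}\int_{\Omega_j}T_jf\le a_j-a_{j+1}$. This telescopes to
\[
\sum_{j\in\mathbb Z}2^{-j}\int_{\Omega_j}T_jf\le\var_\Omega f.
\]
If $Q$ is interior of scale $k$, then $Q^*\subset\Omega_j$ for $j\le k+1$. By separation the sum in (i) is at most a constant times $\sum_j\sum_{k\ge j-1}2^{-k}\int_{\Omega_j}T_jf$, and (i) follows.

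For (ii) put $G_l=B(z,\rho+2^l-2^j)$. Then $G_l-h\subset G_{l+1}$ for $|h|<2^l$, so \eqref{eq_doubling} gives
\[
\int_{G_l}D_lu\le\int_{G_l}T_lu+\frac12\int_{G_{l+1}}D_{l+1}u.
\]
Iterate this from $l=j$ to $l=n-1$, and bound $\int_{G_n}D_nu$ by the triangle inequality.
\end{proof}

\begin{lem}\label{lem_flat}
For every $\kappa>0$ there is an $\eta=\eta(d,\kappa)>0$ with the following property. If $B$ is balanced for $E$ and
\begin{equation}\label{eq_flat}
\sum_{2^j\le2r(B)}\int_BT_j1_E\le\eta|B|,
\end{equation}
then $|(E\triangle H)\cap B|\le\kappa|B|$ for some half-space $H$ that bisects $B$.
\end{lem}

\begin{proof}
Take a sequence of counterexamples $E^i$ with $\eta\to0$, and rescale so that $B$ is the unit ball. Averages over balls of comparable radii $s\le s'$ satisfy $\fint_{|h|<s}\lesssim\fint_{|h|<s'}$ on nonnegative functions. Hence $\int_BT_j1_{E^i}\to0$ for every $j\le0$.

Let $\rho<1$ and choose $n$ with $\rho+2^n\le1$. Lemma~\ref{lem_defect}(ii) gives
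\[
\limsup_{i\to\infty}\int_{B(0,\rho)}D_j1_{E^i}\lesssim2^{j-n}\qquad(j\le n).
\]
The integral bounds the $L^1(B(0,\rho))$ distance from $1_{E^i}$ to its averages over balls of radius $2^j$, and these averages are Lipschitz uniformly in $i$. So a subsequence converges in $L^1(B)$ to some $1_F$. We have $|F|=|B|/2$, and $T1_F(y,h)=0$ for almost every $(y,h)$ with $y\pm h\in B$.

Let $F_1$ be the set of points in $B$ at which $F$ has density one. Let $a,b\in F_1$, possibly equal, and let $s$ be small. For every $y\in B(\frac{a+b}2,s)$, at least half of the $h\in B(\frac{b-a}2,s)$ satisfy $y\pm h\in F$. Thus almost every such $y$ lies in $F$, and so $B(\frac{a+b}2,s)\subset F_1$. This shows that $F_1$ is open and midpoint convex, hence convex. The same holds for $B\setminus F$ in place of $F$. These two disjoint convex sets are separated by a hyperplane, and each has measure $|B|/2$. Therefore $F$ agrees almost everywhere in $B$ with a bisecting half-space, a contradiction.
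\end{proof}

\subsection{A mass estimate}

In this subsection $\Q$ is a weakly $L$-complete collection in $\Omega$, and $\varepsilon=\min\{\theta,1/(2L)\}$. We say that $E$ \emph{splits} $P$ if
\[
\varepsilon|P|\le|E\cap P|\le(1-\varepsilon)|P|.
\]

\begin{lem}\label{lem_stop}
Let $Q\in\Q$ be interior and let $|E\cap Q|\le\frac12(4\Lambda)^{-d}|Q|$. Then there are disjoint available domains $P^i\subset Q$, all split by $E$, with
\[
|E\cap Q|\lesssim\Err(1_E,Q)+\sum_i|P^i|.
\]
\end{lem}

\begin{proof}
Suppose that $Q$ is $L$-linked. For almost every $x\in E\cap Q$, the ratio $|E\cap P_i|/|P_i|$ along the chain of $x$ starts below $1/2$ and tends to one. Let $i$ be the first index at which it is at least $1/2$. If $E$ fills at least half of $P_{i-1}\cap P_i$, then $E$ splits $P_{i-1}$. Otherwise it splits $P_i$. So almost all of $E\cap Q$ is covered by balls $B(c_P,(L+2)\diam P)$, where $P\subset Q$ is available and split by $E$. Apply the Vitali lemma to these balls.

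Suppose that $Q$ is $L$-crossed. The set $E$ fills at most half of $\frac12B(Q)$, so we may take the balls $B_i$ from Lemma~\ref{lem_balanced}(ii). Let $\eta$ correspond to $\kappa=1/(2L)$ in Lemma~\ref{lem_flat}. The balls that violate \eqref{eq_flat} have total measure at most $\eta^{-1}\Err(1_E,Q)$. For each other $B_i$, that lemma gives a half-space, and Definition~\ref{def_weak}(ii) gives an available $P^i\subset B_i$ with
\[
\min\{|P^i\cap E|,|P^i\setminus E|\}\ge|B_i|/(2L).
\]
Then $E$ splits $P^i$ and $|B_i|\le L|P^i|$.
\end{proof}

The next proposition takes the place of the sparse mass estimate \cite[Proposition~3.22]{W}. An interval $(a,b)$ with $b\le a$ is understood to be empty.

\begin{pro}\label{pro_mass}
There is a $v=v(d,L,\Lambda)\in(0,\theta]$ such that every $v$-thin interior $Q\in\Q$ has a separated collection $\P_Q$ of available subdomains with
\[
A(Q)\lesssim\Err(f,Q)+\sum_{P\in\P_Q}\int_{P\times(f_Q,f_P)}\dist(x,P^c)\dd\mu(x,t).
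\]
\end{pro}

\begin{proof}
We may assume that $f_Q=0$ and $A(Q)>0$. Let $k$ be the scale of $Q$, and put $r=r(Q)$ and $C_1=8(4\Lambda)^d$. Choose $v\le\varepsilon/(16C_1)$ so small that every $\Lambda$-domain $P$ with $\varepsilon|P|\le v|Q|$ has $\diam P\le r/32$. Define
\[
b=C_1\frac{A(Q)}{|Q|},\qquad K=\frac{A(Q)}{2v|Q|}\ge\frac{8b}\varepsilon,\qquad u=(-b-f)_+.
\]

\emph{Step 1: a dichotomy.} We show that for every $z\in Q$,
\begin{equation}\label{eq_dich}
\int_{B(z,r/4)}f_+\lesssim\Err(f,Q)\qquad\text{or}\qquad\int_{B(z,r/4)}u\lesssim\Err(f,Q).
\end{equation}
Let $G=B(Q)\cap\{-b\le f\le0\}$. Thinness and Chebyshev's inequality give
\[
|B(Q)\setminus G|\le(v+1/C_1)|Q|\le2^{-d-2}|B(Q)|.
\]
Consider the reflected ball $B'=B(2z-c_Q,r/2)$. One of the sets $B'\cap\{f\le0\}$ and $B'\cap\{f>0\}$ has measure at least $2^{-d-1}|B(Q)|$; call it $F$. For $x\in B(z,r/4)$ we have $2x-B'\subset B(Q)$. Hence the set of $h$ with $x+h\in F$ and $x-h\in G$ has measure at least $2^{-d-2}|B(Q)|$, and all these $h$ satisfy $|h|<2^{k+1}$.

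If $f\le0$ on $F$, then $Tf(x,h)\ge f_+(x)$ for these $h$. If $f>0$ on $F$, then $Tf(x,h)\ge u(x)$. So either $f_+\lesssim T_{k+1}f$ throughout $B(z,r/4)$, or $u\lesssim T_{k+1}f$ throughout $B(z,r/4)$. This proves \eqref{eq_dich}.

Cover $Q$ by boundedly many balls $B(z_i,r/16)$ with $z_i\in Q$. Call $i$ of the first kind if $z_i$ satisfies the first alternative in \eqref{eq_dich}, and of the second kind otherwise.

\emph{Step 2: choice of $\P_Q$.} Since $\int_0^K|E_t\cap Q|\dd t\le Kv|Q|=A(Q)/2$, we have
\begin{equation}\label{eq_above}
A(Q)\le2\int_K^\infty|E_t\cap Q|\dd t.
\end{equation}
For $t>K$ apply Lemma~\ref{lem_stop} to $E_t$. Every resulting domain $P$ has $\varepsilon|P|\le v|Q|$, so $\diam P\le r/32$ and $P\subset B(z_i,r/8)$ for some $i$. Those for which $i$ is of the first kind have total measure at most $\varepsilon^{-1}\sum_i|E_t\cap B(z_i,r/4)|$, with the sum taken over the $i$ of that kind. By \eqref{eq_dich}, the integral of this over $t>K$ is $\lesssim\Err(f,Q)$.

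The other domains belong to the collection $\P'$ of all available $P\subset Q$ that have $\diam P\le r/32$ and lie in $B(z_i,r/8)$ for some $i$ of the second kind. Define
\[
I(P)=\{t>K:E_t\text{ splits }P\},\qquad I_R=\bigcup\{I(P):P\in\P',\ R(P)=R\}.
\]
Each $I(P)$ is an interval. If it is nonempty, then by \eqref{eq_median} its closure contains $\max\{K,m_{R(P)}\}$. So $I_R$ is an interval, possibly with one point removed, and it is bounded by Chebyshev's inequality. Consequently, whenever $|I_R|>0$ there is a $P_R\in\P'$ with $R(P_R)=R$ and $|I(P_R)|\ge|I_R|/3$. Let $\P_Q$ be the collection of these $P_R$.

Disjoint domains $P$ have distinct cubes $R(P)$. Hence at level $t$ the remaining domains have total measure $\lesssim\sum_R|R|1_{I_R}(t)$. With \eqref{eq_above} we obtain
\begin{equation}\label{eq_step2}
A(Q)\lesssim\Err(f,Q)+\sum_{P\in\P_Q}|P|\,|I(P)|.
\end{equation}

\emph{Step 3: a single domain.} We claim that for $P\in\P_Q$,
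\begin{equation}\label{eq_step3}
|P|\,|I(P)|\lesssim\int_{P\times(0,f_P)}\dist(x,P^c)\dd\mu+\int_Pu.
\end{equation}
Let $p<q$ be the endpoints of $I(P)$, so that $p\ge K$. For $t<q$ we have $|E_t\cap P|\ge\varepsilon|P|$. By Lemma~\ref{lem_balanced}(iii), the quantity
\[
X=\int_{(0,\min\{f_P,q\})}|P\setminus E_t|\dd t
\]
is therefore bounded by a constant times the first term on the right of \eqref{eq_step3}. If $f_P\ge(p+q)/2$, then $X\ge\varepsilon|P|(q-p)/2$ and the claim holds. Otherwise
\[
\varepsilon|P|(q-f_P)\le\int_P(f-f_P)_+=\int_P(f_P-f)_+\le\int_Pu+\int_{(-b,f_P)}|P\setminus E_t|\dd t.
\]
If $f_P\ge b$, the last integral is at most $2X$, because its integrand is nondecreasing. Since $q-f_P\ge(q-p)/2$, the claim follows. If $f_P<b$, the last integral is at most $2b|P|$. Using $\varepsilon q\ge8b$ we then get
\[
\int_Pu\ge(\varepsilon q-3b)|P|\ge\varepsilon|P|(q-p)/2.
\]
This proves \eqref{eq_step3}.

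\emph{Step 4: the negative part.} Let $P\in\P_Q$ have scale $j$. The function $u$ vanishes on $P\cap E_K$, which has measure at least $\varepsilon|P|$. So $u\lesssim D_ju$ on $P$. Choose $n$ with $r/32<2^n\le r/16$; then $j\le n$. Let $i$ range over the indices of the second kind. Separation and Lemma~\ref{lem_defect}(ii) give
\[
\sum_{P\in\P_Q}\int_Pu\lesssim\sum_i\sum_{j\le n}\int_{B(z_i,r/8)}D_ju\lesssim\sum_i\int_{B(z_i,r/4)}\Bigl(u+\sum_{l<n}T_lu\Bigr)\lesssim\Err(f,Q).
\]
The last step uses \eqref{eq_dich} and $T_lu\le T_lf$. Together with \eqref{eq_step2} and \eqref{eq_step3} this proves the proposition.
\end{proof}

\subsection{Combining the results}

\begin{proof}[Proof of Theorem~\ref{theo_finite}(i)]
Let $\Q$ be the weakly complete collection. Take $v$ from Proposition~\ref{pro_mass} and $\S$ from Proposition~\ref{pro_reduce}. These propositions and Lemma~\ref{lem_defect}(i) give
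\[
\var_\Omega\M_\A f\lesssim\var_\Omega f+\int w\dd\mu,
\qquad
w(x,t)=\sum_{\substack{Q\in\S\\x\in Q,\ f_Q<t}}\frac1{\diam Q}\sum_{\substack{P\in\P_Q\\x\in P,\ f_P>t}}\dist(x,P^c).
\]
It suffices to show that $w\lesssim1$. Fix $(x,t)$ for which the outer sum is not empty. Let $Q_1$ be a domain of smallest diameter in that sum, and put $\rho=\diam Q_1$.

Every $P$ that occurs satisfies $\dist(x,P^c)<\rho$. Indeed, otherwise $Q_1\subset B(x,\rho)\subset P$. As $P$ is available, this forces $P\in\Q$. Since $\diam P\ge2\rho$ and $f_P>t>f_{Q_1}$, the domain $Q_1$ would be hidden.

Because $\S$ and each $\P_Q$ are separated, we conclude that
\[
w(x,t)\lesssim\sum_{2^k\ge\rho}2^{-k}\sum_{j\le k}\min\{\rho,2^j\}\lesssim\sum_{2^k\ge\rho}\frac\rho{2^k}\Bigl(1+\log\frac{2^k}\rho\Bigr)\lesssim1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo_finite}(ii)]
Let $0<v\le\theta$, let $Q$ be a $v$-thin interior domain of scale $k$, and let $t>f_Q$. If $|E_t\cap Q^*|\le2^{-d-2}|Q^*|$, then $E_t$ fills at most a quarter of $B(x,2^k)$ for each $x\in Q$. Hence $T_k1_{E_t}\ge1/2$ on $E_t\cap Q$. Otherwise both $E_t$ and its complement have measure $\gtrsim2^{kd}$ in $Q^*$, and the relative isoperimetric inequality gives
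\[
|E_t\cap Q|\le v|Q|\lesssim v2^k\H(\partial_*E_t\cap Q^*).
\]
Integration over $t$ yields $A(Q)\lesssim\Err(f,Q)+v2^k\mu(Q^*\times\R)$. In a separated collection with $N$ scales the balls $Q^*$ have overlap $\lesssim N$. So Proposition~\ref{pro_reduce} and Lemma~\ref{lem_defect}(i) give
\[
\var_\Omega\M_\A f\lesssim\bigl(v^{-\frac{d-1}d}+Nv\bigr)\var_\Omega f.
\]
Choose $v=\theta N^{-d/(2d-1)}$.
\end{proof}

\section{Local integrability and approximation}\label{sec_approx}

\begin{proof}[Proof of Theorem~\ref{theo_main}]
The local integrability is Lemma~\ref{lem_cited}(ii). For each rational $q$, the open set $\bigcup\{Q\in\Q:f_Q>q\}$ is the union of countably many of these $Q$. Hence there are finite collections $\A_1\subset\A_2\subset\ldots\subset\Q$ such that $\M_{\A_n}f$ increases to $\M_\Q f$. All these functions lie between $f$ and $\M_\Q f$, so they converge in $L^1_\loc(\Omega)$. By lower semicontinuity,
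\begin{equation}\label{eq_approx}
\var_\Omega\M_\Q f\le\sup\{\var_\Omega\M_\A f:\A\subset\Q\text{ finite}\}.
\end{equation}
This holds for any collection of $\Lambda$-domains in $\Omega$, and with Theorem~\ref{theo_finite}(ii) it proves (ii).

For (i) let $\Q_n=\{Q\in\Q:\diam Q\le n\}$. A subdomain of a member of $\Q_n$ that is available for $\Q$ is also available for $\Q_n$. So $\Q_n$ is weakly $L$-complete. Let $\Q_n'$ consist of its members that are not hidden in $\Q_n$. Diameters in $\Q_n$ are bounded, so every $Q\in\Q_n$ is contained in some $P\in\Q_n'$ with $f_P\ge f_Q$. Thus $\M_{\Q_n}f=\M_{\Q_n'}f$. Now \eqref{eq_approx} for $\Q_n'$ and Theorem~\ref{theo_finite}(i) give $\var_\Omega\M_{\Q_n}f\lesssim\var_\Omega f$. Let $n\to\infty$ and use lower semicontinuity again.
\end{proof}

\section{Counterexamples}

\subsection{Dyadic cubes along a hyperplane}\label{sec_example}

Let $\gamma=\gamma(d)>0$ be a small constant. Given $N\ge1$, let $\delta$ be the largest power of two with $N\le\gamma\delta^{1-2d}$. Then $\delta\le1/(8d)$ if $\gamma$ is small, and
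\begin{equation}\label{eq_N}
N\sim\gamma\delta^{1-2d},\qquad N\delta^d\sim\gamma^{\frac d{2d-1}}N^{\frac{d-1}{2d-1}}.
\end{equation}
Put $\tau=\delta/(1-\delta)$ and $s(x)=x_1+\ldots+x_d-\tau$. Let $f$ vanish outside $(-2,2)^d$, and inside this cube define
\[
f(x)=\begin{cases}0,&s(x)>d\delta,\\j/(2N),&d\delta^{j+1}<s(x)\le d\delta^j,\quad1\le j\le N,\\1,&s(x)\le d\delta^{N+1}.\end{cases}
\]
The superlevel sets at levels in $(0,1)$ are convex subsets of $(-2,2)^d$, so $\var f\lesssim1$.

Let $\A_j$ consist of the dyadic cubes in $(-1,1)^d$ of side $\delta^j$ whose lowest vertex has coordinate sum $\delta+\ldots+\delta^j$. This number is a multiple of $\delta^j$, and such a cube is determined by the first $d-1$ coordinates of that vertex. Hence $\#\A_j\sim\delta^{-j(d-1)}$. Put $\A=\A_1\cup\ldots\cup\A_N$.

On $Q\in\A_j$ the function $s$ ranges over $(-\tau\delta^j,(d-\tau)\delta^j)$. So $f\ge j/(2N)$ on $Q$, with equality outside the simplex $Q\cap\{s\le d\delta^{j+1}\}$, and $f=1$ on the simplex $Q\cap\{s<0\}$. Both simplices have measure comparable to $\delta^d|Q|$. Therefore there are $c_0,C_0>0$, depending only on $d$, with
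\begin{equation}\label{eq_avg}
\frac j{2N}+c_0\delta^d\le f_Q\le\frac j{2N}+C_0\delta^d\qquad(Q\in\A_j).
\end{equation}

For $Q\in\A_j$ let $Q'=Q+\delta^je_1$, and let $F_Q$ be the relatively open common face of $Q$ and $Q'$. On $F_Q$ we have $\delta^j/2<s<d\delta^j$, so all these faces are disjoint. On $Q'$ we have $\delta^j/2<s<(d+1)\delta^j$. In particular $f\le j/(2N)$ on $Q'$, and $Q'$ meets no cube of $\A_i$ with $i\ge j$.

If $Q'$ meets $P\in\A_i$ with $i<j$, then $Q'\subset P\cap\{s<(d+1)\delta^{i+1}\}$, a set of diameter $\lesssim\delta^{i+1}$. For a given $P$ this happens for $\lesssim\delta^{(i+1-j)(d-1)}$ cubes $Q\in\A_j$. Summing over $P$ we get
\begin{equation}\label{eq_block}
\#\Bigl\{Q\in\A_j:Q'\cap\bigcup\A_i\ne\emptyset\Bigr\}\lesssim\delta^{d-1}\#\A_j\qquad(i<j).
\end{equation}
Call $Q\in\A_j$ \emph{good} if $Q'$ meets no cube of $\A_i$ with $j-2C_0N\delta^d<i<j$. There are at most $2C_0\gamma\delta^{1-d}$ such $i$. By \eqref{eq_block} we can fix $\gamma$ so that at least half of the cubes in each $\A_j$ are good. For a good $Q\in\A_j$, \eqref{eq_avg} gives
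\begin{equation}\label{eq_jump}
\M_\A f\ge\frac j{2N}+c_0\delta^d\quad\text{on }Q,\qquad\M_\A f\le\frac j{2N}\quad\text{on }Q'.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theo_sharp}]
The upper bound is Theorem~\ref{theo_main}(ii). By \eqref{eq_jump}, $\M_\A f$ jumps by at least $c_0\delta^d$ across $F_Q$ for every good $Q$. For each $j$ these faces have total area $\gtrsim1$. So by \eqref{eq_N},
\[
\var_{(-2,2)^d}\M_\A f\gtrsim N\delta^d\gtrsim N^{\frac{d-1}{2d-1}},
\]
while $\A$ has $N$ scales and $\var f\lesssim1$.

For the last assertion take examples $(f^n,\A^n)$ for which the left side is at least $2^n$, and translate the $n$-th one by $8ne_1$. Then $f=\sum_{n\ge1}2^{-n}f^n$ and $\Q=\bigcup_n\A^n$ have the required properties.
\end{proof}

\begin{rem}
In the last example we may add to $\Q$ all dyadic cubes on which $f$ is constant. This leaves $\M_\Q f$ unchanged and makes the maximum with $f$ redundant almost everywhere. Thus the extension to arbitrary collections of dyadic cubes that is indicated in Remark~1.4 of the arXiv version of \cite{Wdyad} requires a completeness hypothesis, such as the one in Proposition~1.6 there.
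\end{rem}

\begin{rem}
The other question in \cite[Remark~2.7]{W} is whether, for $L$-complete collections, the maximum with $f$ can be omitted. It cannot. Let $n=\lfloor\gamma\delta^{1-d}\rfloor$, and let $\A'$ consist of the maximal cubes of $\A_1\cup\ldots\cup\A_n$. For small $\gamma$, \eqref{eq_block} shows that $F_Q\subset\partial_*\bigcup\A'$ for at least half of the $Q\in\A_j$, for each $j\le n$. So $\bigcup\A'$ has perimeter $\gtrsim n$.

Let $\Omega=Q_0\supset(-3,3)^d$ be a cube of side $100d$ that has $\{s=0\}$ as a midplane. The cubes of $\A'$ are disjoint and all meet this plane. Hence no member of $\Q=\A'\cup\{Q_0\}$ lies in one of the $2^d$ children of a member, and $\Q$ is $2^d$-complete. For $g=1_{(-2,2)^d}$ the function $x\mapsto\sup_{x\in Q\in\Q}g_Q$ equals $1$ on $\bigcup\A'$ and $g_{Q_0}\le1/2$ on the rest of $\Omega$. Its variation is $\gtrsim n$, which is unbounded as $\delta\to0$.
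\end{rem}

\subsection{Necessity of the crossing condition}

\begin{proof}[Proof of Theorem~\ref{theo_char}]
If (i) holds, then every member of every collection $\Q\supset\P$ of $\Lambda'$-domains is $L$-crossed, and Theorem~\ref{theo_main}(i) gives (ii). Cubes are $\sqrt d$-domains, so (ii) implies (iii).

Suppose that (i) fails. Take $f$ and $\A$ from Section~\ref{sec_example} with $N$ large. Then choose $\varrho$ large, and finally $\eta>0$ small. Assertion (iii) is invariant under similarities. So we may assume that (i) fails, with $|B|/L\le\eta$, for $H=\{s<0\}$ and the ball $B$ of radius $\varrho$ centered at the point of $\partial H$ closest to the origin. That is,
\begin{equation}\label{eq_nocross}
\min\{|P\cap H|,|P\setminus H|\}<\eta\qquad\text{for all }P\in\P\text{ with }P\subset B.
\end{equation}
We claim that for $j\le N-d$, $Q\in\A_j$ and $x\in Q'$, every $P\in\P$ that contains $x$ satisfies
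\begin{equation}\label{eq_claim}
f_P\le\frac j{2N}+\frac{c_0}2\delta^d.
\end{equation}

If $P\not\subset B$, then $|P|\gtrsim\varrho^d$, and \eqref{eq_claim} holds for large $\varrho$ because $\int f\le4^d$. Next, put $\rho=\delta^j/(4\sqrt d)$. On $B(x,\rho)$ we have $s>\delta^j/4$ and hence $f\le j/(2N)$. This settles the case $\diam P\le\rho$.

It remains to consider $P\subset B$ with $\diam P>\rho$. The star in $P$ that contains $x$ shows that
\[
|P\setminus H|\ge|P\cap B(x,\rho)|\gtrsim\rho^d\gtrsim\delta^{Nd}.
\]
For small $\eta$, \eqref{eq_nocross} therefore forces $|P\cap H|<\eta$. Moreover,
\[
|P\cap\{0\le s\le d\delta^{j+d+1}\}|\lesssim\delta^{j+d+1}(\diam P)^{d-1}\lesssim\delta^{d+1}|P|,
\]
and $f\le(j+d)/(2N)$ on $\{s>d\delta^{j+d+1}\}$. Consequently
\[
f_P\le\frac j{2N}+\frac d{2N}+C_{d,\Lambda}\bigl(\delta^{d+1}+\eta\delta^{-Nd}\bigr).
\]
By \eqref{eq_N} we have $1/N\lesssim\delta^{2d-1}\le\delta^{d+1}$. So \eqref{eq_claim} holds if $N$ is large and $\eta$ is small.

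By \eqref{eq_jump} and \eqref{eq_claim}, $\M_{\P\cup\A}f$ jumps by at least $c_0\delta^d/2$ across $F_Q$ for every good $Q\in\A_j$ with $j\le N-d$. Hence
\[
\var\M_{\P\cup\A}f\gtrsim(N-d)\delta^d\gtrsim N^{\frac{d-1}{2d-1}},\qquad\var f\lesssim1.
\]
Since $N$ is arbitrarily large, (iii) fails.
\end{proof}

\end{document}
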